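\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem*{thn}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Locally reducible Artin groups without Euclidean triangles are CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an Artin group, of any dimension, is CAT(0) as soon as each triangle of its defining graph is hyperbolic or of type $(2,2,m)$. In particular, Haettel's theorem that Artin groups with all labels at least $5$ are CAT(0) remains true when the label $2$ is also allowed. The bound $5$ is then optimal: we give an Artin group with labels $2$ and $4$ which is not CAT(0).
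\end{abstract}

\section*{Introduction}

Let $\Gamma$ be a finite simple graph with vertex set $S$, each edge of which carries an integer label $m\geq 2$. Write $w_m(s,t)$ for the alternating word $sts\cdots$ with $m$ letters. The Artin group $A(\Gamma)$ is generated by $S$, with one relation $w_m(s,t)=w_m(t,s)$ for each edge $\{s,t\}$ labeled $m$. Its \emph{dimension} is the largest size of a subset of $S$ which generates a finite subgroup of the associated Coxeter group.

A triangle of $\Gamma$ with labels $(p,q,r)$ is \emph{spherical}, \emph{Euclidean} or \emph{hyperbolic} according as $\frac1p+\frac1q+\frac1r$ is greater than, equal to or less than $1$. The group $A(\Gamma)$ is said to be:
\begin{itemize}
\item of \emph{large type} if no label is less than $3$,
\item of \emph{XXL type} if no label is less than $5$,
\item \emph{even} if no label is odd, and \emph{right-angled} if $2$ is the only label,
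\item \emph{locally reducible} if each spherical triangle is of type $(2,2,m)$ (see~\cite{Cha00}).
\end{itemize}

A group is \emph{CAT(0)} if it acts geometrically, that is, properly and cocompactly by isometries, on a proper CAT(0) space. We are concerned with the following problem of Charney~\cite{ChaP}.

\begin{question}
Which Artin groups are CAT(0)?
\end{question}

It was conjectured in~\cite{Hae} that all of them are. This was recently disproved in~\cite{OAI}, by an example on $116$ generators with labels $2$ and $3$. The known positive cases include:
\begin{enumerate}
\item Right-angled Artin groups (see~\cite{CDb}).
\item Several families of dimension $2$ (see~\cite{BM00}, \cite{BC}).
\item Spherical Artin groups of rank $3$, and Artin groups of type FC and dimension $3$ (see~\cite{Bra}, \cite{Bel}).
\item Braid groups on at most $7$ strands (see~\cite{BM10}, \cite{HKS}, \cite{Jeo}).
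\item Artin groups of XXL type (see~\cite{Hae}).
\end{enumerate}
The last result is our starting point. Its precise form is as follows.

\begin{thn}[Haettel \cite{Hae}]
An Artin group of XXL type has a finite, locally CAT(0), piecewise Euclidean classifying complex of dimension $3$. With at least three generators, it contains a rank one isometry of the universal cover.
\end{thn}

Groups of XXL type have dimension at most $2$. We extend the CAT(0) property to a class in which generators may commute and the dimension is unbounded.

\begin{mthm}\label{thm:main}
Let $A(\Gamma)$ be a locally reducible Artin group of dimension $d$ such that $\Gamma$ has no Euclidean triangle. Then $A(\Gamma)$ is the fundamental group of a compact locally CAT(0) space of dimension at most $2d$. In particular it is CAT(0).

If each label is either $2$ or at least $5$, the space can be chosen to be a finite piecewise Euclidean complex of dimension at most $3d/2$.
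\end{mthm}

The hypotheses on triangles are automatic when there is no label $3$ or $4$. For XXL type, the second assertion gives back Haettel's dimension $3$. Theorem~\ref{thm:main} also covers all even Artin groups without a $(2,4,4)$ triangle, among them those of type FC. For a concrete example, take any complete graph and distribute the labels $2$ and $5$ arbitrarily.

One would like to drop the hypothesis on Euclidean triangles. This is impossible, even in the absence of the label $3$.

\begin{mthm}\label{thm:counter}
There is an Artin group on $16$ generators, with all labels in $\{2,4\}$, which is not CAT(0).
\end{mthm}

This group is even and locally reducible. Together with the example of~\cite{OAI}, the two theorems determine which labels can be freely combined with commutation relations.

\begin{mcor}
Let $M\subset\{2,3,4,\dots\}$ contain $2$. All Artin groups with labels in $M$ are CAT(0) if and only if $M$ contains neither $3$ nor $4$.
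\end{mcor}

We do not settle the corresponding question when $3\in M$ and $2\notin M$, since large type groups may have $(3,3,3)$ triangles. Nor do we treat the rank one part of Haettel's theorem. Its consequence, acylindrical hyperbolicity, has been extended in~\cite{Vas} and~\cite{Mas}.

The general theory of CAT(0) groups yields the following.

\begin{mcor}
Let $A$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item The conjugacy problem in $A$ is solvable, and the Dehn function of $A$ is at most quadratic (see~\cite[III.$\Gamma$.1]{BH}).
\item The Farrell--Jones conjectures in $K$- and $L$-theory hold for $A$ (see~\cite{BL}, \cite{Weg}).
\end{itemize}
\end{mcor}

As in~\cite{BC} and~\cite{Hae}, we let each dihedral Artin group act on a product $Y\times\R$, and as in~\cite{Hae} the generators move only slightly along $\R$. The main new ingredient is a choice of $Y$ whose angles come arbitrarily close to those of the Coxeter chamber. The pieces are then assembled with Moussong's lemma, in the spirit of Charney's treatment of the Deligne complex in~\cite{Cha00}.

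Theorem~\ref{thm:counter} rests on a comparison between translation lengths and sums of angles. Obstructions of this kind were used for actions on $2$-dimensional spaces in~\cite{BC}, \cite{Cri} and~\cite{CP}, and in any dimension for the $(3,3,3)$ triangle in~\cite{OAI}.

\section{Blocks for dihedral Artin groups}

We use freely the following facts from~\cite{BH}.
\begin{itemize}
\item Gluing CAT(0) spaces along complete convex subsets, in the pattern of a tree, gives a CAT(0) space (II.11).
\item A Euclidean cone is CAT(0) if and only if its base is CAT(1) (II.3.14).
\item A compact, locally CAT(1) length space without embedded circles of length less than $2\pi$ is CAT(1) (II.4.16).
\item A complete, simply connected, locally CAT(0) length space is CAT(0) (II.4.1).
\end{itemize}

Fix $m\geq3$ and let $A=\gen{a,b\mid w_m(a,b)=w_m(b,a)}$. Given $R>0$ and a generator $s$, let $X_s$ be a circle of length $1$ with a segment of length $R$ attached. The free end of the segment is the basepoint $x_0$.

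\begin{defi}
A \emph{$\kappa$-block} for $A$ is a compact locally CAT(0) length space $X$ containing $X_a$ and $X_b$, with $X_a\cap X_b=\{x_0\}$, such that:
\begin{itemize}
\item $\pi_1(X,x_0)=A$, and the loops of $X_a$ and $X_b$ represent $a$ and $b$;
\item near $x_0$, the space $X$ is a Euclidean sector of angle $\pi-\kappa$ bounded by the two segments;
\item near any other point of $X_s$, the pair $(X,X_s)$ is isometric to the pair $(X_s\times[0,\infty),X_s\times\{0\})$.
\end{itemize}
\end{defi}

\begin{pro}\label{pro:block}
If $\frac\pi m<\kappa\leq\frac\pi2$ and $R$ is large enough, then $A$ has a $\kappa$-block of dimension at most $4$. If $\kappa=\frac{\pi}{m-1}$, it has one which is a finite $3$-dimensional piecewise Euclidean complex.
\end{pro}

Put $t=ab$ and $\Delta=w_m(a,b)$, so that $t^m=\Delta^2$ is central. We recall the presentations (see~\cite{BM00}, \cite{Hae})
$$A=\gen{t,\Delta\mid t^m=\Delta^2}\ \ (m\text{ odd}),\qquad A=\gen{a,t\mid at^{m/2}=t^{m/2}a}\ \ (m\text{ even}).$$
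They show that $A$ is torsion-free and acts on an $m$-regular tree $T$: the Bass--Serre tree, with the vertices of valence $2$ erased when $m$ is odd. The vertices of $T$ are the cosets $gv_0$, where $v_0=\gen t$. Each $g\in A$ determines an edge $e_g$ from $gv_0$ to $ga^{-1}v_0=gbv_0$, and $e_g=e_{g'}$ if and only if $g'\in g\gen\Delta$. For $s\in\{a,b\}$, the edges $e_{gs^k}$, $k\in\Z$, are distinct and form a line, which $gsg^{-1}$ translates by one edge.

The group $G=A/\gen{t^{6m}}$ acts geometrically on $T$. Let $\Theta$ be the graph whose vertices are the cosets $g\gen a$ and $g\gen b$ in $G$, with one edge $g$ joining $g\gen a$ to $g\gen b$ for each $g\in G$. To a vertex $\mu=g\gen s$ of $\Theta$ we associate the line $L_\mu=\bigcup_k e_{gs^k}$ of $T$.

For a vertex $v$ of $T$, let $C_v\subset\Theta$ be the union of the edges $g$ such that $v\in e_g$. Thus $\mu\in C_v$ if and only if $v\in L_\mu$. The finite graph $C_{v_0}$ is a closed path with successive edges $w_j(a,b)$, $j\in\Z/12m\Z$. The $j$-th edge joins $\mu_j$ to $\mu_{j+1}$, where $\mu_0=\gen b$, $\mu_1=\gen a$ and $\mu_{j+2}=t\mu_j$.

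In the next lemma, distances in $T$ are counted in edges, and $\lambda=2\cos\frac\pi m$.

\begin{lem}\label{lem:norm}
The graph $\Theta$ has girth at least $2m$. Moreover there is a $G$-equivariant family of positive functions $h_v$ on the vertices of $\Theta$, indexed by the vertices of $T$, such that:
\begin{enumerate}
\item[(i)] $h_v(\mu')+h_v(\mu'')\geq\lambda h_v(\mu)$ whenever $\mu',\mu''$ are distinct neighbours of $\mu$;
\item[(ii)] $h_v(\mu)=1$ if $v\in L_\mu$, and $h_v(\mu)^2\geq1+d(v,L_\mu)$ in general;
\item[(iii)] if the edge $g$ joins $\mu$ to $\nu$, and $v\in L_\mu$ is at distance $k$ from $e_g$, then $h_v(\nu)^2=1+\lambda^2k(k+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the classical representation of $A$ onto a Hecke group. Let $u_j\in\R^2$ be the unit vector of argument $j\pi/m$, so that $u_{j-1}+u_{j+1}=\lambda u_j$. Let $\omega$ be the area form with $\omega(u_j,u_{j+1})=1$, and let $\tau_j(x)=x+\lambda\,\omega(u_j,x)u_j$. Since $\tau_j(u_{j-1})=-u_{j+1}$ and $u_m=-u_0$, we have
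$$\tau_j\tau_{j-1}\tau_j^{-1}=\tau_{j+1},\qquad\tau_m=\tau_0.$$
It follows that $w_j(\tau_1,\tau_0)=\tau_j\cdots\tau_1$, and then that $w_m(\tau_1,\tau_0)=w_m(\tau_0,\tau_1)$. So $a\mapsto\tau_1$, $b\mapsto\tau_0$ is a representation of $A$. The element $t$ acts as $\tau_{j+1}\tau_j$ for every $j$, hence sends $u_j$ to $-u_{j+2}$. It is therefore the rotation of angle $\pi+\frac{2\pi}m$, and the representation factors through $G$.

\emph{Girth.} Let $\R$ be the universal cover of the circle of directions in $\R^2$. Each $\tau_j$ has a unique lift to $\R$ with fixed points. These lifts satisfy the same relations, so they define an action of $A$ on $\R$. Every power of $a$ or $b$ fixes a coset of $\pi\Z$, and so moves each point by less than $\pi$. The element $t$ translates by at least $\pi-\frac{2\pi}m\geq\frac\pi3$ in absolute value.

A cycle of length $n<2m$ in $\Theta$ expresses some $t^{6mk}\in A$ as an alternating product of $n$ nonzero powers of $a$ and $b$. Comparing displacements gives $k=0$. This contradicts~\cite[Lemma~6]{AS}, by which such a product can be trivial only if $n\geq2m$.

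\emph{The functions.} Attach to the vertices $g\gen b$ and $g\gen a$ the vectors $\pm gu_0$ and $\pm gu_1$. The vector of $\mu_j$ is then $\pm u_j$. Let $h_{v_0}(\mu)$ be the Euclidean norm of the vector of $\mu$. This function is $t$-invariant, so we may set $h_{gv_0}(\mu)=h_{v_0}(g^{-1}\mu)$. We have
$$a^ku_0=u_0-k\lambda u_1,\qquad b^ku_1=u_1+k\lambda u_0.$$
Hence, with suitable signs, the vectors of $\mu'$ and $\mu''$ differ by a nonzero integer multiple of $\lambda$ times the vector of $\mu$. The triangle inequality gives (i). Computing the norms of the displayed vectors gives (iii).

It is enough to prove (ii) for $v_0$, and the first assertion is clear. For each $v$, the vectors of $C_v$ span $m$ lines. They cut the projective line into $m$ intervals, one for each edge of $T$ at $v$. Put $c_j=\sin\frac{j\pi}m/\sin\frac\pi m$, which is at least $1$ for $1\leq j\leq m-1$. Apart from $\pm u_0$ and $\pm u_1$, the vectors of $C_{v_0}$ and of $C_{bv_0}$ are respectively
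$$\pm(c_{j-1}u_0-c_ju_1)\quad\text{and}\quad\pm(c_{j-1}u_0+c_ju_1),\qquad 2\leq j\leq m-1.$$
By equivariance, when we cross an edge from $v'$ to $v$, the $m-2$ new lines of $C_v$ lie in the interval of $C_{v'}$ associated with that edge. If this interval is the positive span of the common vectors $p,q$, the new vectors are $\pm(cp+c'q)$ with $c,c'\geq1$.

Along a geodesic issuing from $v_0$ these intervals are nested, so they have angle at most $\frac\pi m<\frac\pi2$. The new vectors thus have squared norm at least $|p|^2+|q|^2$. From the second step on, at least one of $p,q$ was new at the previous step. By induction, the new vectors at step $n$ have squared norm at least $n+1$. Finally, if $v_0\notin L_\mu$, the vector of $\mu$ is new at the vertex of $L_\mu$ nearest to $v_0$. This proves (ii).
\end{proof}

\begin{lem}\label{lem:Y}
Let $\beta=\frac\pi2-\frac\pi{2m}$ and $0<\eta<\frac\beta2$. The group $G$ acts geometrically on a proper CAT(0) space $Y$ of dimension at most $3$, in which $a$ and $b$ have the same translation length. They have axes which are joined by a geodesic segment, called the \emph{bridge}, making an angle at least $\pi-\frac{\pi}{2m}-3\eta$ with both directions of each axis. Near each endpoint of the bridge, $Y$ is a Euclidean cone.
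\end{lem}

\begin{proof}
\emph{Step 1: a tree of convex sets.} Give the edges of $\Theta$ length $\frac\pi m$, and let $Z$ be the Euclidean cone over $\Theta$, with apex $o$. It is CAT(0) by Lemma~\ref{lem:norm}, and has one sector for each $g\in G$. We identify a vertex $\mu$ of $\Theta$ with the point at distance $1$ from $o$ on its ray.

Extend $h_v$ linearly to each sector. Property (i) says that $h_v$ is convex across each ray. It is also nonnegative and vanishes at $o$, so it is convex on $Z$. Hence
$$D_v=\{y\in Z: h_v(y)\leq1\}$$
is closed and convex. It meets the sector between $\mu$ and $\nu$ in the triangle with vertices $o$, $\mu/h_v(\mu)$ and $\nu/h_v(\nu)$. By (ii), for any $\delta>0$ only finitely many $\mu$ satisfy $1/h_v(\mu)>\delta$. So $D_v$ lies within $\delta$ of a finite union of triangles and segments, and it is compact.

Give the edges of $T$ a small length $\ell$, to be chosen below, and let $T_v$ be the closed ball of radius $\ell/2$ about $v$. Set
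$$W=\bigcup_v T_v\times D_v\ \subset\ T\times Z,$$
with its length metric. The pieces for adjacent vertices $v,v'$ meet along the convex set $\{x\}\times(D_v\cap D_{v'})$, where $x$ is the midpoint of $[v,v']$. So $W$ is a proper CAT(0) space, on which $G$ acts geometrically.

Let $x_g$ be the midpoint of $e_g$. The lines $L_{\mu_1}\times\{\mu_1\}$ and $L_{\mu_0}\times\{\mu_0\}$ are axes of $a$ and $b$, with translation length $\ell$. The bridge is $\{x_1\}\times[\mu_0,\mu_1]$. In $W$ it is perpendicular to the axes, so we now remove part of $W$ to enlarge the angles.

\emph{Step 2: cutting notches.} Let $\mu$ be an endpoint of the edge $g$ of $\Theta$. In the sector of $g$, use polar coordinates $(r,\varphi)$ centered at $\mu$, with $\varphi=0$ pointing to $o$. For $v\in L_\mu$, let $\alpha_v$ be the angle at $\mu$ of the triangle cut out by $D_v$ in this sector. By (iii), $\alpha_v=\beta$ at both ends of $e_g$, and $\alpha_v$ decreases to $0$ as $v$ moves away from $e_g$. So there is $K=K(m,\eta)$ such that $d(x,x_g)\leq K\ell$ whenever $x\in T_v$ and $\alpha_v\geq\eta$.

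The function $f=r\cos(\varphi-\eta)$ is affine on the sector. For each $v\in L_\mu$, remove from $T_v\times D_v$ the points $(x,y)$, with $y\neq\mu$ in the sector of $g$, such that
$$\varphi(y)>\eta\quad\text{and}\quad d(x,x_g)>f(y)\tan\eta.$$
We call the removed set a notch. Let $Y$ be what remains of $W$ after doing this for all pairs $(\mu,g)$, with its length metric. Notches are open, and each piece of $W$ meets finitely many of them. So $Y$ is closed and $G$-invariant. It contains the axes and the bridge.

Choose $\rho=\rho(m)>0$ such that the balls $B(\mu,\rho)\subset Z$ are disjoint, meet no other ray, and miss $D_v$ for $v\notin L_\mu$. This is possible because $h_v\geq1$ at all vertices, and $h_v(\mu)\geq\sqrt2$ for such $v$. On a notch we have $r\cos\beta\tan\eta\leq K\ell$. We fix $\ell$ so small that this forces $r<\rho/2$, and that $K\ell<\sin\eta$.

\emph{Step 3: $Y$ is CAT(0).} Away from the closures of the notches, $Y$ is locally isometric to $W$. Inside $T\times B(\mu,\rho)$, it agrees with the following model. For each edge $g$ at $\mu$, consider the convex set $Q=\{d(x,x_g)\leq f\tan\eta\}$ in $T\times\R^2$, and put
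$$P_g^-=\bigcup_{v\in L_\mu}T_v\times\{0\leq\varphi\leq\min(\alpha_v,\eta)\},\qquad
P_g^+=Q\cap\bigcup_{\alpha_v\geq\eta}T_v\times\{\eta\leq\varphi\leq\alpha_v\},$$
where the planar sectors are closed and unbounded. The model is the union of the spaces $P_g^-\cup P_g^+$, glued along their common subset $\bigl(\bigcup_{v\in L_\mu}T_v\bigr)\times\{\varphi=0\}$.

Each $P_g^\pm$ is a chain of convex subsets of $T\times\R^2$ glued along convex subsets, so it is CAT(0). The intersection
$$F_g=P_g^-\cap P_g^+=Q\cap\Bigl(\Bigl(\bigcup_{\alpha_v\geq\eta}T_v\Bigr)\times\{\varphi=\eta\}\Bigr)$$
is convex in $T\times\R^2$, because the vertices with $\alpha_v\geq\eta$ form an interval of $L_\mu$. It is therefore convex in both $P_g^-$ and $P_g^+$. The common subset above is convex for the same reason. So the model is CAT(0), and $Y$ is locally CAT(0). This description also shows that the length metric of $Y$ induces the subspace topology. Thus $Y$ is proper and $G$ acts on it geometrically.

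Suppose that $(x,y)\in T_v\times D_v$, that $y'\in[o,y]$, and that $(x,y')$ lies in a notch. Then $\varphi(y)\geq\varphi(y')>\eta$. Moreover $f(y')\tan\eta<K\ell<f(o)\tan\eta$, so $f(y)\leq f(y')$. Hence $(x,y)$ lies in the notch as well. Consequently, radial contraction in $Z$ is a deformation retraction of $Y$ onto $T\times\{o\}$. So $Y$ is simply connected, and hence CAT(0).

\emph{Step 4: the angles.} The model is a Euclidean cone near $(x_g,\mu)$. Take $g=1$. The bridge starts in $P_g^+$, so every path in the link from a direction of the axis to the direction of the bridge passes through a direction of $F_g$.

All directions of $F_g$ are within $\eta$ of the ray $\{x_g\}\times\{\varphi=\eta\}$. In $T\times Z$, this ray is perpendicular to the axis and makes an angle $\beta-\eta$ with the bridge. The path therefore has length at least
$$\Bigl(\frac\pi2-\eta\Bigr)+(\beta-2\eta)=\pi-\frac\pi{2m}-3\eta.\qedhere$$
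\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:block}]
Write $\kappa=\frac\pi m+8\eta$ and take $Y$ from Lemma~\ref{lem:Y}. Let $A$ act diagonally on $Y\times\R$, where $a$ and $b$ translate $\R$ by $\ell\tan\eta$. The kernel of $A\to G$ acts geometrically on $\R$, so the action of $A$ is geometric. It is free because $A$ is torsion-free. Let $X'$ be the quotient.

Place the bridge at height $0$. The axes of $a$ and $b$ through its endpoints are tilted by $\eta$ from the horizontal. So they make angles at least $\pi-\frac\pi{2m}-4\eta=\pi-\frac\kappa2$ with the bridge.

Distinct translates of these two axes are disjoint: they either have different $Z$-coordinates or are vertical translates of each other. Distinct translates of the bridge are disjoint too, and they meet translates of the axes only at their endpoints. Hence $X'$ contains two disjoint simple closed geodesics representing $a$ and $b$, joined by an embedded geodesic segment $[p_a,p_b]$. Rescale so that both loops have length $1$.

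For $R$ large, there is a Euclidean pentagon $p_aq_ax_0q_bp_b$ with the given side $[p_a,p_b]$, with $|x_0q_a|=|x_0q_b|=R$, and with successive angles
$$\frac{\pi+\kappa}2,\quad\frac\pi2,\quad\pi-\kappa,\quad\frac\pi2,\quad\frac{\pi+\kappa}2.$$
Attach it to $X'$ along $[p_a,p_b]$. For $s\in\{a,b\}$, attach also a flat cylinder $(\R/\Z)\times[p_s,q_s]$, gluing the circle at $p_s$ to the loop of $s$, and $\{0\}\times[p_s,q_s]$ to the side of the pentagon. Call the result $X$, and let $X_s$ be the union of $[x_0,q_s]$ and the circle at $q_s$.

The space $X$ deformation retracts to $X'$ and satisfies the three conditions on a block. Away from $p_a$ and $p_b$, it is locally obtained by convex gluings. The link of $p_s$ in $X$ is its link in $X'$ together with a tripod. Two legs, of length $\frac\pi2$, end at the two directions of the loop. The third, of length $\frac{\pi+\kappa}2$, ends at the direction of the bridge. An embedded circle running through the tripod has length at least $\pi+\pi$ or $(\pi+\frac\kappa2)+(\pi-\frac\kappa2)$. So the link is CAT(1), and $X$ is a $\kappa$-block.

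\medskip

Now let $\kappa=\frac\pi{m-1}$. Here a simpler space replaces $Y$. In $H=A/\gen{\Delta^2}$, consider the $2m$ elements $g_j=w_j(a,b)$, $j\in\Z/2m\Z$, which satisfy $g_{j+m}=g_j\Delta$. Build a complex $P$ from isosceles triangles with a common apex $c$ and unit legs: a triangle $cg_jg_{j+1}$ with apex angle $\kappa$ for each $j$, and a triangle $cg_jg_{j+m}$ with apex angle $\pi-\kappa$ for each pair $\{j,j+m\}$.

A cycle in the link of $c$ using zero, one, or at least two triangles of the second kind has length at least
$$2m\kappa,\qquad m\kappa+(\pi-\kappa),\qquad 2\kappa+2(\pi-\kappa)$$
respectively. All three are at least $2\pi$. The other links are trees, so $P$ is CAT(0).

The element $t$ acts on $P$. Take one translate of $P$ for each vertex of $T$, and glue the translates at the two ends of $e_g$ along the segment $[g,g\Delta]$. This gives a CAT(0) $2$-complex $Y'$ on which $H$ acts geometrically.

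Let $s^\pm$ be the direction from $1$ to $s^{\pm1}$. The link of $1$ consists of two tripods with legs $\frac{\pi-\kappa}2,\frac{\pi-\kappa}2,\frac\kappa2$, joined at the ends of their third legs. The free ends are $a^+,b^-$ in one tripod and $a^-,b^+$ in the other. These two pairs make the angle $\pi-\kappa$, and all other pairs make the angle $\pi$. In particular the edges $[s^k,s^{k+1}]$ form an axis of $s$.

Let $A$ act on $Y'\times\R$ so that the axes of $a$ and $b$ through $(1,0)$ are both tilted upwards by $\frac\kappa2$. The angles $(a^+,b^+)$ and $(a^-,b^-)$ become $\pi-\kappa$. The angles $(a^+,b^-)$ and $(a^-,b^+)$ have cosine $-\sin^2\frac\kappa2-\cos^2\frac\kappa2\cos\kappa\leq-\cos\kappa$, so they are at least $\pi-\kappa$. The quotient is a finite $3$-complex, in which these axes give two simple loops meeting in a single point $p$.

Rescale, and attach the cylinders and the polygon as before, now with $p_a=p_b=p$. The polygon is a quadrilateral with angle $\kappa$ at $p$. The link of $p$ gains a tree with ends $a^\pm,b^\pm$, in which $s^+$ and $s^-$ are at distance $\pi$ and the other pairs of ends are at distance $\pi+\kappa$. Again every embedded circle has length at least $2\pi$, and we obtain a $\kappa$-block.
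\end{proof}

\section{The general case of locally reducible Artin groups}

We now take products of blocks and glue them together, much as the Salvetti complex of a right-angled Artin group is assembled from products of circles.

We use Moussong's lemma (see~\cite[Lemma~I.7.4]{Dav}). It concerns a finite piecewise spherical simplicial complex whose edges have length at least $\frac\pi2$. Such a complex is CAT(1) provided that a set of pairwise adjacent vertices spans a simplex whenever the matrix of cosines of its edge lengths, with $1$ on the diagonal, is positive definite.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\kappa_2=\frac\pi2$. For each label $m\geq3$ of $\Gamma$, choose $\kappa_m\in(\frac\pi m,\frac\pi2]$ so that
$$\kappa_p+\kappa_q+\kappa_r\leq\pi$$
for every triangle $(p,q,r)$ of $\Gamma$ which is not of type $(2,2,m)$. This is possible because these triangles are hyperbolic. If there is no label $3$ or $4$, we take $\kappa_m=\frac\pi{m-1}\leq\frac\pi4$. For each edge $e$ with label $m\geq3$, let $X_e$ be a $\kappa_m$-block given by Proposition~\ref{pro:block}, with the same $R$ for all edges.

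Let $N$ be the simplicial complex whose simplices are the cliques $\sigma$ of $\Gamma$ in which the edges with label at least $3$ are pairwise disjoint. Such a clique is partitioned into \emph{components}, namely these edges and the remaining vertices. Distinct components commute, and $|\sigma|\leq d$. Give an edge labeled $m$ the length $\pi-\kappa_m$, and metrize each simplex as the spherical join of its components.

The cosine matrix of a triangle $(p,q,r)$ is positive definite exactly when $\kappa_p+\kappa_q+\kappa_r>\pi$. Hence a clique with positive definite cosine matrix has only triangles of type $(2,2,m)$, and is a simplex of $N$. By Moussong's lemma $N$ is CAT(1), and therefore so is the link of each of its simplices.

For $\sigma\in N$, let $X_\sigma=\prod_cX_c$ be the product over the components of $\sigma$, and let $X_\emptyset=\{x_0\}$. If $\sigma\subset\tau$, the inclusions $\{x_0\}\subset X_s\subset X_e$ give an inclusion $X_\sigma\subset X_\tau$. Let
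$$X_\Gamma=\bigcup_{\sigma\in N}X_\sigma$$
be the union along these inclusions, with its length metric. It is compact, and $X_\sigma\cap X_\tau=X_{\sigma\cap\tau}$.

In each block, $X_a\cup X_b$ has a polyhedral neighbourhood, so all the inclusions are cofibrations. By van Kampen's theorem, $\pi_1(X_\Gamma,x_0)$ is the colimit of the groups $\pi_1(X_\sigma,x_0)=A(\sigma)$. This colimit is $A(\Gamma)$, since every vertex and edge of $\Gamma$ belongs to $N$.

Let $x\in X_\Gamma$, let $\sigma$ be the smallest simplex with $x\in X_\sigma$, and let $\tau\supset\sigma$. For each component $c$ of $\tau$, there are three possibilities for the coordinate $x_c\in X_c$.
\begin{itemize}
\item If $c\subset\sigma$, then $X_c$ is a factor of $X_\sigma$.
\item If $c\cap\sigma=\emptyset$, then $x_c=x_0$, and near this point $X_c$ is the Euclidean cone over the spherical simplex $c$.
\item If $c$ is an edge and $c\cap\sigma=\{s\}$, then $x_c\in X_s\setminus\{x_0\}$, and near this point $X_c$ is $X_s\times[0,\infty)$.
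\end{itemize}
Thus, near $x$, the space $X_\tau$ is the product of $X_\sigma$ with the Euclidean cone over $\lk(\sigma,\tau)$. These descriptions are compatible with inclusions. So near $x$, the space $X_\Gamma$ is the product of $X_\sigma$ with the Euclidean cone over $\lk(\sigma,N)$, where $\lk(\emptyset,N)=N$. Both factors are locally CAT(0), hence so is $X_\Gamma$.

Finally, a component with one vertex contributes $1$ to $\dim X_\sigma$, and a component with two vertices contributes at most $4$. So $\dim X_\Gamma\leq2d$. If there is no label $3$ or $4$, the blocks are finite $3$-complexes, and $X_\Gamma$ is a finite piecewise Euclidean complex of dimension at most $3d/2$.
\end{proof}

\section{An even Artin group which is not CAT(0)}

Let $\Lambda$ be the graph on $\Z/8\Z$ in which $i$ is adjacent to $i\pm1$ and $i+4$. It has no triangle, each of its edges lies in an induced $4$-cycle $(i,i+1,i+5,i+4)$, and among any four vertices two are adjacent.

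Let $\Gamma$ consist of two copies of $\Lambda$ with all edges labeled $2$, together with an edge labeled $4$ from each vertex of the first copy to each vertex of the second. We will show that $A=A(\Gamma)$ is not CAT(0).

Every triangle of $\Gamma$ is of type $(2,4,4)$. So $A$ has dimension $2$, and hence cohomological dimension $2$ by~\cite{CDa}. By~\cite{vdL}, any set of vertices generates the Artin group of the subgraph it induces.

Assume from now on that $A$ acts geometrically on a proper CAT(0) space $X$, and write $|g|$ for translation length. If $g$ and $h$ generate $\Z^2$, they translate a flat plane by independent vectors (see~\cite[II.7.1]{BH}). Their \emph{deviation} $\dev(g,h)\in(-\frac\pi2,\frac\pi2)$ is $\frac\pi2$ minus the angle between these vectors. It is invariant under simultaneous conjugation, and changes sign when one element is inverted.

By~\cite[II.6.8]{BH}, translation in the direction of the axes of $g$ defines a homomorphism $\chi_g$ from the centralizer of $g$ to $\R$. It satisfies
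$$\chi_g(g)=|g|,\qquad\chi_g(h)=|h|\sin\dev(g,h).$$

\begin{lem}\label{lem:cycle}
Let $g_i\in A$, $i\in\Z/n\Z$, be such that the groups $\gen{g_i,g_{i+1}}$ are isomorphic to $\Z^2$, and any two of them intersect in a group of rank at most $1$. Then
$$\sum_i\pm\dev(g_i,g_{i+1})\leq(n-4)\frac\pi2$$
for each choice of signs with an even number of minus signs.
\end{lem}

\begin{proof}
After inverting some of the $g_i$, we may assume that all signs are positive. Let $F_i$ be a flat for $\gen{g_i,g_{i+1}}$, and join the attracting points of $g_i$ and $g_{i+1}$ by the short arc in $\partial F_i$. We must show that the resulting loop $c$ has Tits length at least $2\pi$.

If it does not, then $c$ lies in an open ball of radius $\pi$ in the Tits boundary, which is CAT(1). So $c$ is null-homotopic there, and therefore also in the visual boundary $\partial X$ (see~\cite[II.9]{BH}).

By properness, a ray asymptotic to both $F_i$ and $F_j$ stays close to an orbit of the intersection of the two groups. So $\partial F_i\cap\partial F_j$ is finite for $i\neq j$. Hence some open subarc of $c$ is traversed exactly once. Collapsing its complement gives a map from the image of $c$ to the circle, of degree one on $c$.

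By~\cite{GO}, $k=\dim\partial X$ is finite and $H^{k+1}_c(X)\neq0$. Since $H^*_c(X)=H^*(A;\Z A)$, we get $k\leq1$. On a compact metric space of dimension at most $1$, every map from a closed subset to the circle extends to the whole space. So $c$ is not null-homotopic in $\partial X$, a contradiction.
\end{proof}

For $n=4$ the admissible sign vectors span $\R^4$ and are stable under negation, so all four deviations vanish. Applying this to the $4$-cycles of $\Lambda$, we find that $\dev(a,c)=0$ for each edge $\{a,c\}$ labeled $2$. The next lemma shows what this implies for the $(2,4,4)$ triangles.

\begin{lem}\label{lem:244}
Let $a,b,c$ span a triangle of $\Gamma$, where $\{a,c\}$ is labeled $2$. Then at least one of the following two inequalities fails:
$$|b|\cos\dev\bigl(b,(sb)^2\bigr)\leq|s|\cos\dev\bigl(s,(sb)^2\bigr),\qquad s\in\{a,c\}.$$
\end{lem}

\begin{proof}
\emph{Step 1: equations.} Consider a sphere with five punctures $p,p',1,2,3$. By~\cite[Section~2]{CC}, the group $\gen{a,b,c}$ is the group of orientation-preserving mapping classes fixing each of $1,2,3$.

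By the \emph{twist} of an arc joining two punctures, we mean the positive Dehn twist about the curve surrounding it. Then $a$, $b^2$ and $c$ are the twists of a chain of arcs $1p$, $pp'$ and $p'2$. Say that a twist has type $b^2$ if its arc joins $p$ to $p'$, type $a_j$ if it joins $j$ to $p$ or $p'$, and type $z_j$ if it joins the two numbered punctures other than $j$. Thus $a$, $c$, $(ab)^2$, $(cb)^2$ have types $a_1$, $a_2$, $z_1$, $z_2$.

Twists of disjoint arcs generate $\Z^2$, and two such groups coming from different pairs of arcs intersect in rank at most $1$. Any two pairs of disjoint arcs with the same types are in the same orbit of $\gen{a,b,c}$. So lengths and deviations depend only on types. Normalize $|b|=1$ and put
$$l_j=|a_j|,\quad r_j=\tfrac12|z_j|,\quad\beta_j=\dev(b^2,z_j),\quad\theta_j=\dev(a_j,z_j),\quad\gamma_i=\dev(a_i,a_3).$$
Here and below $j\in\{1,2,3\}$, $i\in\{1,2\}$ and $i'=3-i$. All $l_j$ and $r_j$ are positive, and $\dev(a_1,a_2)=0$.

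By the lantern relation, the twist $g$ of an arc is the product of the twists of the sides of a triangle, disjoint from the arc, on the other three punctures. Apply $\chi_g$ to this relation. For types $b^2$ and $z_j$ we get
\begin{gather}
r_1\sin\beta_1+r_2\sin\beta_2+r_3\sin\beta_3=1,\label{e:b}\\
r_j=\sin\beta_j+l_j\sin\theta_j.\label{e:z}
\end{gather}
For types $a_i$ and $a_3$, after eliminating $r_j$ with \eqref{e:z}, we get
\begin{gather}
l_i\cos2\theta_i=2\sin\beta_i\sin\theta_i+l_3\sin\gamma_i,\label{e:ai}\\
l_3\cos2\theta_3=2\sin\beta_3\sin\theta_3+l_1\sin\gamma_1+l_2\sin\gamma_2.\label{e:a3}
\end{gather}

\emph{Step 2: inequalities.} A circle through the five punctures is cut into five arcs. Taking every second arc gives a $5$-cycle of twists to which Lemma~\ref{lem:cycle} applies. For $\{j,k,n\}=\{1,2,3\}$, the cyclic orders $(p,p',k,n,j)$ and $(p,j,p',k,n)$ give cycles of types
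$$(b^2,z_j,a_j,a_k,z_k)\quad\text{and}\quad(a_j,a_k,a_n,a_j,z_j).$$
Next, take a triangle on $p,p',i$ which separates the two other punctures, and join those by three arcs, one across each side. This gives a $6$-cycle of type $(b^2,z_i,a_i,z_i,a_i,z_i)$.

Put $\rho_j=|\beta_j+\theta_j|$. In a cycle containing the term $\dev(a_1,a_2)=0$, the other signs are unrestricted. So Lemma~\ref{lem:cycle} yields
\begin{gather}
\rho_1+\rho_2\leq\tfrac\pi2,\qquad\rho_i+\rho_3+\gamma_i\leq\tfrac\pi2,\label{e:pent}\\
|\gamma_1|+|\gamma_2|+2|\theta_j|\leq\tfrac\pi2,\qquad|\beta_i+2\theta_i|\leq\tfrac\pi2.\label{e:hex}
\end{gather}

Suppose now that both inequalities of the statement hold. With $\tau_i=\sin(\beta_i+\theta_i)\tan\theta_i$, they read
\begin{equation}\label{e:hyp}
l_i\geq\frac{\cos\beta_i}{\cos\theta_i}=\cos\rho_i+\tau_i.
\end{equation}
Since $\cos2\theta_i\geq0$, we deduce from \eqref{e:ai} and \eqref{e:hex} that
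$$l_3\sin\gamma_i\geq\frac{\cos(\beta_i+2\theta_i)}{\cos\theta_i}=\cos\rho_i-\tau_i\geq0.$$
In particular $\gamma_i\geq0$. Define
$$\eps=\frac\pi4-\frac{\gamma_1+\gamma_2}2,\qquad\delta_i=\frac\pi2-\rho_i-\gamma_i-\eps=\gamma_{i'}+\eps-\rho_i,\qquad\delta=\frac{\delta_1+\delta_2}2.$$
By \eqref{e:pent} and \eqref{e:hex},
\begin{equation}\label{e:bounds}
|\theta_j|\leq\eps\leq\frac\pi4,\qquad\delta=\frac\pi4-\frac{\rho_1+\rho_2}2\geq0,\qquad0\leq\rho_3\leq\delta_i+\eps\leq\frac\pi2.
\end{equation}
Hence $\tau_i\leq\sin\rho_i\tan\eps$, and
\begin{equation}\label{e:l3}
l_3\sin\gamma_i\geq\cos\rho_i-\tau_i\geq\frac{\sin(\gamma_i+\delta_i)}{\cos\eps}.
\end{equation}

\emph{Step 3: two degenerate cases.} Suppose $\eps=0$. Then all $\theta_j$ vanish, so $r_j=\sin\beta_j$ and $\beta_j=\rho_j>0$. By \eqref{e:bounds} we have $0<\beta_3\leq\delta$, and so $\beta_1+\beta_2+\beta_3\leq\frac\pi2-\delta$. Then $\sum\sin^2\beta_j\leq\sin^2\bigl(\sum\beta_j\bigr)<1$, contrary to \eqref{e:b}.

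Suppose $\gamma_1=\gamma_2=\delta_1=\delta_2=0$. Then $\eps=\rho_i=\frac\pi4$ and equality holds in \eqref{e:l3}, which forces $\beta_i=0$. So \eqref{e:b} gives $r_3\sin\beta_3=1$, while \eqref{e:z} and \eqref{e:a3} give $r_3\cos2\theta_3=\sin\beta_3$. Thus $\beta_3>0$ and $\cos2\theta_3=\sin^2\beta_3$, and then $\theta_3>0$ by \eqref{e:a3}. But now $\beta_3+\theta_3=\rho_3\leq\frac\pi4$ implies $\cos2\theta_3\geq\sin2\beta_3>\sin^2\beta_3$, a contradiction.

So $\eps>0$ and, since $\delta\geq0$, some $i$ satisfies $\delta_i\geq0$ and $0<\gamma_i+\delta_i\leq\frac\pi2$. For this $i$, \eqref{e:l3} gives $l_3\geq1$.

\emph{Step 4: the main estimate.} Multiply \eqref{e:ai} by $\cos\gamma_{i'}$, sum over $i$, and add \eqref{e:a3}. As $\sin(\gamma_1+\gamma_2)=\cos2\eps$, the result is
\begin{equation}\label{e:sum}
E_1+E_2+l_3(\cos2\theta_3-\cos2\eps)=2\sin\beta_3\sin\theta_3,
\end{equation}
where
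$$E_i=k_il_i-2\sin\beta_i\sin\theta_i\cos\gamma_{i'},\qquad k_i=\cos2\theta_i\cos\gamma_{i'}-\sin\gamma_i.$$
From $\sin\gamma_i=\cos(2\eps+\gamma_{i'})$ we get $k_i\geq\sin2\eps\sin\gamma_{i'}\geq0$. Using first \eqref{e:hyp} and then $\tau_i\leq\sin\rho_i\tan\eps$, we obtain
\begin{equation}\label{e:E}
\begin{aligned}
E_i&\geq(\cos\rho_i-\tau_i)\cos\gamma_{i'}-(\cos\rho_i+\tau_i)\sin\gamma_i\\
&\geq\frac{\cos(\rho_i+\eps)\cos\gamma_{i'}-\cos(\rho_i-\eps)\cos(2\eps+\gamma_{i'})}{\cos\eps}=2\sin\eps\sin\delta_i.
\end{aligned}
\end{equation}
By \eqref{e:bounds} we have $|\delta_1-\delta_2|\leq\frac\pi2$, so $\sin\delta_1+\sin\delta_2\geq\sqrt2\sin\delta$.

Put $\theta=|\theta_3|$. If $\beta_3\theta_3>0$, then $|\beta_3|=\rho_3-\theta\leq\delta+(\eps-\theta)$. This gives the second inequality below, which is trivial when $\beta_3\theta_3\leq0$. The first comes from \eqref{e:sum}, \eqref{e:E} and $l_3\geq1$:
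$$\sqrt2\sin\eps\sin\delta+\sin(\eps+\theta)\sin(\eps-\theta)\ \leq\ \sin\beta_3\sin\theta_3\ \leq\ \sin\theta\,\bigl(\sin\delta+\sin(\eps-\theta)\bigr).$$
Both $\sqrt2\sin\eps$ and $\sin(\eps+\theta)$ exceed $\sin\theta$. Hence $\delta=0$, $\theta=\eps$ and $\beta_3=0$.

Then $\rho_3=\eps$, so \eqref{e:bounds} gives $\delta_i\geq0$, and thus $\delta_1=\delta_2=0$. By \eqref{e:sum}, equality holds throughout \eqref{e:E}. So $\rho_i=\gamma_{i'}+\eps>0$ and $\tau_i=\sin\rho_i\tan\eps$, which means $(\beta_i,\theta_i)=\pm(\gamma_{i'},\eps)$. The sign is positive because $r_i>0$. Note also that $\rho_1+\rho_2=\frac\pi2$, so $0<\rho_i<\frac\pi2$.

We claim that $r_i\sin\beta_i<\sin^2\rho_i$. This is clear if $\beta_i=0$. Otherwise $k_i>0$, so \eqref{e:hyp} is an equality and \eqref{e:z} gives $r_i=\sin\rho_i/\cos\eps$. Then
$$r_i\sin\beta_i=\sin^2\rho_i-\sin\rho_i\cos\rho_i\tan\eps<\sin^2\rho_i.$$
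The left side of \eqref{e:b} is therefore less than $\sin^2\rho_1+\sin^2\rho_2=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
For each edge $\{s,s'\}$ labeled $4$, put $z=(ss')^2=(s's)^2$. Orient the edge from $s$ to $s'$ so that $|s|\cos\dev(s,z)\leq|s'|\cos\dev(s',z)$. There are $64$ such edges and $16$ vertices, so some vertex $b$ has at least four outgoing edges. Their endpoints lie in one copy of $\Lambda$, so two of them, $a$ and $c$, are adjacent. The triangle $a,b,c$ contradicts Lemma~\ref{lem:244}. Hence $A$ is not CAT(0).
\end{proof}

\end{document}
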